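\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\indic}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Reg}{\operatorname{Reg}}
\numberwithin{equation}{section}

\title{Screening and Exact Asymptotics of the Optimal\\ $L^2$ Discrepancy in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The least $L^2$ discrepancy of $N$ points in the unit cube of $\R^d$ has order $(\log N)^{(d-1)/2}$, by the work of Roth, Davenport and Frolov. We prove that for every $d\geq2$ it is asymptotic to $\kappa_d(\log N)^{(d-1)/2}$ for some constant $\kappa_d$, and that the same constant governs the extreme and the periodic $L^2$ discrepancies. The proof averages the discrepancy over boxes of all shapes and then cancels the boundary terms by a screening construction. We deduce explicit bounds for $\kappa_d$ in all dimensions. In the plane they give $0.1146<\kappa_2<0.1245$, whereas the lower limit of the normalized discrepancy was previously known to lie between $0.0515$ and $0.1761$.
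\end{abstract}

\noindent\textbf{AMS Classification:} Primary 11K38; Secondary 11K06, 41A60, 42C10, 65D32.\\
\textbf{Keywords:} Discrepancy; Roth's theorem; Irregularities of distribution; Haar functions; Screening; Fibonacci lattice; Dedekind zeta function.

\section{Introduction}

Let $d\geq2$ and let $P=(p_1,\dots,p_N)$ be a family of $N$ points of $[0,1)^d$, with repetitions allowed. Its deviation from uniformity is the signed measure $\nu_P:=\sum_j\delta_{p_j}-N\,dx$, and its $L^2$ discrepancy is
$$
L(P):=\left(\int_{[0,1]^d}\big|\nu_P([0,x))\big|^2\,dx\right)^{1/2},
$$
where $[a,b):=\prod_i[a_i,b_i)$. We write $\mathcal L_d(N)$ for the infimum of $L(P)$ over all families of $N$ points. Since $L$ is continuous, this infimum is unchanged if the points are required to be distinct.

In 1954 Roth \cite{Roth54} proved that $\mathcal L_d(N)\geq c_d(\log N)^{(d-1)/2}$. This order is attained, as was shown by Davenport \cite{Dav} for $d=2$, and by Roth \cite{Roth80} and Frolov \cite{Frolov} for all $d$. Explicit examples in all dimensions are due to Chen and Skriganov \cite{CS}. These results leave open whether $\mathcal L_d(N)$ obeys an asymptotic law, that is, whether
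\begin{equation}\label{ratio}
\frac{\mathcal L_d(N)}{(\log N)^{(d-1)/2}}
\end{equation}
converges as $N\to+\infty$. To our knowledge this was not known in any dimension $d\geq2$.

The lower and upper limits of \eqref{ratio} have been estimated separately. Hinrichs and Markhasin \cite{HM} bounded \eqref{ratio} from below by
\begin{equation}\label{HMbound}
\frac{7}{27\cdot2^{2d-1}(\log2)^{(d-1)/2}\sqrt{(d-1)!}}.
\end{equation}
For $d=2$, Hinrichs and Larcher \cite{HL} showed that the lower limit exceeds $0.0515$ and that the upper limit exceeds $0.0610$. In the other direction, the scrambled Hammersley sets of Faure, Pillichshammer, Pirsic and Schmid \cite{FPPS} give the value $0.179\ldots$ along a subsequence. Symmetrized Fibonacci sets give $0.176\ldots$, see Bilyk, Temlyakov and Yu \cite{BTY} and Borda \cite{Borda}.

Two variants of $L$ give no special role to the origin. The extreme and the periodic $L^2$ discrepancies are defined by
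$$
L^{\ext}(P)^2:=\iint_{x\leq y}\big|\nu_P([x,y))\big|^2dx\,dy,\qquad
L^{\per}(P)^2:=\iint\big|\nu_P\big(x+[0,\ell)\bmod\Z^d\big)\big|^2dx\,d\ell,
$$
where all variables run over $[0,1]^d$ and $x\leq y$ is meant coordinatewise. Their infima $\mathcal L_d^{\ext}(N)$ and $\mathcal L_d^{\per}(N)$ have the same order as $\mathcal L_d(N)$, see \cite{HKP,KP}. Our main result is the following.

\begin{thm}\label{main}
For every $d\geq2$ there is a constant $\kappa_d\in(0,+\infty)$ such that
$$
\lim_{N\to+\infty}\frac{\mathcal L_d(N)}{(\log N)^{(d-1)/2}}
=\lim_{N\to+\infty}\frac{\mathcal L^{\ext}_d(N)}{(\log N)^{(d-1)/2}}
=\lim_{N\to+\infty}\frac{2^{-d/2}\mathcal L^{\per}_d(N)}{(\log N)^{(d-1)/2}}=\kappa_d.
$$
\end{thm}

Because the three limits agree, we may bound $\kappa_d$ from below on the torus, where Fourier series are available, and from above by lattices, for which $L^{\ext}$ is easy to average. Let $g(y):=2\pi e^{2y}\exp(-\pi e^{2y})$, which is a probability density on $\R$, and let $\beta_d$ be the maximum of its $d$-fold convolution $g^{*d}$.

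\begin{thm}\label{bounds}
Let $d\geq2$ and let $\K$ be a totally real number field of degree $d$, with discriminant $\Delta_\K$, regulator $\Reg_\K$ and Dedekind zeta function $\zeta_\K$. Then $\beta_d<0.482$ and
\begin{equation}\label{twosided}
\frac{1}{4\beta_d(2\pi)^d}\ \leq\ (d-1)!\,\kappa_d^2\ \leq\ \frac{2\Delta_\K\,\zeta_\K(2)}{(2\pi)^{2d}\Reg_\K}.
\end{equation}
In particular
$$
0.1146<\kappa_2\leq\kappa_{\mathrm{Fib}}:=\Big(60\sqrt5\,\log\frac{1+\sqrt5}{2}\Big)^{-1/2}=0.12445\ldots
$$
\end{thm}

Asymptotically, the lower bound improves on \eqref{HMbound} for every $d$, by a factor which grows exponentially with $d$. In the plane, the upper bound improves on symmetrized Fibonacci sets by a factor $\sqrt2$. We do not determine $\kappa_d$, but for $d=2$ its value is tied to a known conjecture.

\begin{conjecture}\label{conjHO}
\textnormal{(Hinrichs and Oettershagen, \cite{HO})} When $N$ is a Fibonacci number, the Fibonacci lattice minimizes $L^{\per}$ among families of $N$ points of $[0,1)^2$.
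\end{conjecture}

Fibonacci lattices satisfy $L^{\per}\sim2\kappa_{\mathrm{Fib}}\sqrt{\log N}$, see \cite{HKP,BTY,Borda}. By Theorem \ref{main}, Conjecture \ref{conjHO} would therefore imply that $\mathcal L_2(N)\sim\kappa_{\mathrm{Fib}}\sqrt{\log N}$ along all integers.

\medskip

To prove Theorem \ref{main} we start from a very large family which nearly realizes the lower limit, and cut out of it a random box of random shape. On average, the points in this box have no larger normalized extreme discrepancy. Their ordinary discrepancy contains additional boundary terms, of the same order as the main term, which we cancel by placing new points in a thin layer around the box. Averaging over blow-ups and screening in a boundary layer are used in a similar way by Sandier and Serfaty \cite{SS} for Coulomb gases. The screening needed here is of a different kind, because the boundary terms involve all scales at once. We group these scales into a small number of grids, and for each grid we fill the layer with translates of one low-discrepancy set. Moving points between these translates adds to the discrepancy function exactly the indicator of a box.

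The paper is organized in the following way. Section \ref{secW} introduces a relaxed energy and recalls a construction of Halton and Roth. The averaging argument is in Section \ref{secBlow}, and the screening, which completes the proof of Theorem \ref{main}, is in Section \ref{secScreen}. Theorem \ref{bounds} is proved in Section \ref{secBounds}. Unless otherwise stated, $C$ and the implied constants depend only on $d$, and $\|\cdot\|$ is the norm of $L^2([0,1]^d)$.

\section{Relaxed Energy}\label{secW}

\subsection{Potential and Haar expansion}

It is convenient to let the number of points differ from the density of the background.

\begin{defi}
Let $Q$ be a finite family of points of $[0,1)^d$, let $t>0$, and set $\nu:=\sum_{q\in Q}\delta_q-t\,dx$. The \textbf{discrepancy function} of $(Q,t)$ is $D(x):=\nu([0,x))$, for $x\in[0,1]^d$. Its \textbf{potential} and its \textbf{energy} are
$$
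F:=\prod_{i=1}^d(\mathrm{Id}-\mathsf A_i)D,\qquad W(Q,t):=\|F\|^2,
$$
where $\mathsf A_i$ is the average over $x_i\in[0,1]$. We set
$$
w(N):=\inf\{W(Q,N):\#Q\leq2N\},\qquad \gamma:=\liminf_{N\to+\infty}\frac{w(N)}{(\log_2N)^{d-1}}.
$$
\end{defi}

The function $F$ is defined at every point, and $F-D$ is a sum of functions each of which is independent of one variable. Hence, for $a\leq b$ in $[0,1]^d$,
\begin{equation}\label{corners}
\nu([a,b))=\sum_{\sigma\in\{0,1\}^d}(-1)^{d-|\sigma|}F\big(a+\sigma(b-a)\big).
\end{equation}
Here and below, products of vectors are taken coordinatewise and $|\sigma|=\sum_i\sigma_i$. Applying in each variable the identity $\iint_{x<y}(f(y)-f(x))^2=\int(f-\int f)^2$, we get
\begin{equation}\label{Wext}
W(Q,t)=\iint_{x\leq y}|\nu([x,y))|^2\,dx\,dy.
\end{equation}

A dyadic box $R\subset[0,1)^d$ has \textbf{shape} $r\in\Z_{\geq0}^d$ if its sides have lengths $2^{-r_i}$. Its \textbf{level} is $|r|$. The number of shapes of level $k$ is $b(k):=\binom{k+d-1}{d-1}$. Let $h_R$ be the tensor product Haar function of $R$, with values $\pm1$ on $R$. These functions form an orthogonal basis of the range of the orthogonal projection $\prod_i(\mathrm{Id}-\mathsf A_i)$, so that
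$$
F=\sum_Rc_Rh_R,\qquad W(Q,t)=\sum_R|R|\,c_R^2,\qquad c_R:=\frac1{|R|}\int Dh_R.
$$
By Fubini's theorem, $c_R$ is the integral against $\nu$ of the function $q\mapsto|R|^{-1}\int_{x>q}h_R$, which is bounded by $1$ and vanishes outside $R$. Therefore
\begin{equation}\label{cR}
|c_R|\leq\#(Q\cap R)+t|R|.
\end{equation}
The same formula shows that the coefficients are local and scale invariant. Namely, if $U\supset R$ is a dyadic box, and if we restrict $\nu$ to $U$ and push it forward by the affine rescaling of $U$ onto $[0,1)^d$, then the coefficient of the image of $R$ is still $c_R$.

\subsection{Comparison of the three discrepancies}

We denote by $\|\cdot\|_*$ the $L^2$ norm on $[0,1]^d$ for the measure $\bigotimes_i(dx_i+\delta_1)$, and we write $\|f\|_*^2=\|f\|^2+\|f\|_\partial^2$. Thus $\|f\|_\partial$ measures $f$ on the faces, of all dimensions, on which some coordinates equal $1$. In particular $|f(1,\dots,1)|\leq\|f\|_\partial$.

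For a family $P$ of $N$ points, let $D_P$ be the discrepancy function of $(P,N)$ and let $S(k):=\sum_je^{2\pi ik\cdot p_j}$. Parseval's identity gives
\begin{equation}\label{perFourier}
L^{\per}(P)^2=\sum_{k\in\Z^d\setminus\{0\}}\theta(k)|S(k)|^2,\qquad
\theta(k):=\prod_{k_i=0}\frac13\prod_{k_i\neq0}\frac1{2\pi^2k_i^2}.
\end{equation}

\begin{lemma}\label{compare}
Every family $P$ of $N$ points satisfies
$$
\sqrt{w(N)}\leq L^{\ext}(P)\leq L(P),\qquad
\sqrt{w(N)}\leq2^{-d/2}L^{\per}(P)\leq L(P)+C\|D_P\|_\partial.
$$
\end{lemma}

\begin{proof}
By \eqref{Wext}, $L^{\ext}(P)^2=W(P,N)$, and $F$ is an orthogonal projection of $D_P$. This gives the first two inequalities (see also \cite{KP}).

Next we translate $P$ by a uniform random vector modulo $\Z^d$. By \eqref{Wext}, the mean energy of the translate is given by the integral which defines $L^{\per}(P)^2$, with the additional weight $\prod_i(1-\ell_i)$. This is the sum \eqref{perFourier} with $\frac13$ replaced by $\frac1{12}$ and $\frac1{2\pi^2k_i^2}$ replaced by $\frac1{4\pi^2k_i^2}$. Hence $w(N)\leq2^{-d}L^{\per}(P)^2$.

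Finally, the indicator of the arc from $x_i$ to $y_i$ is $\indic_{[0,y_i)}-\indic_{[0,x_i)}+\indic_{\{x_i>y_i\}}\indic_{[0,1)}$. We multiply over $i$, expand, and integrate against $\nu_P$. The terms in which the third summand never appears add up to a function of $(x,y)\in[0,1]^{2d}$ whose squared $L^2$ norm is $2^dW(P,N)\leq2^dL(P)^2$. Each of the other terms has norm at most $\|D_P\|_\partial$.
\end{proof}

Together with the upper bound of \cite{Roth80,Frolov}, the lemma shows that $\gamma<+\infty$.

\subsection{The sets of Halton and Roth}

The next lemma is due to Halton \cite{Halton} and Roth \cite{Roth80}. We include the proof because we need both estimates for the same set.

\begin{lemma}\label{HR}
For every $M\geq2$ there is a random family $Z$ of $M$ points of the torus $[0,1)^d$ with the following properties.
\begin{enumerate}
\item Almost surely, $\big|\#(Z\cap B)-M|B|\big|\leq C(\log M)^{d-1}$ for every product of arcs $B$.
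\item If $B$ is a product of arcs whose first factor is the whole circle, then
$$\E\big|\#(Z\cap B)-M|B|\big|^2\leq C(\log M)^{d-2}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $p_1,\dots,p_{d-1}$ are the first primes. Let $\tau_i$ be independent uniform $p_i$-adic integers, and let $\phi_i(\sum_ka_kp_i^k):=\sum_ka_kp_i^{-k-1}$. The points of $Z$ are
$$
\big(\phi_1(\tau_1+j),\dots,\phi_{d-1}(\tau_{d-1}+j),\,j/M\big),\qquad0\leq j<M.
$$
Almost surely no $\tau_i$ lies in $\Z$. Then $\phi_i(\tau_i+j)$ belongs to a given interval $[ap_i^{-r},(a+1)p_i^{-r})$ exactly when $j$ belongs to a certain class modulo $p_i^r$. It is enough to treat the boxes $B=[0,x)$.

By the Chinese remainder theorem, the counting error is at most $2$ for the product of $d-1$ such intervals with $[0,x_d)$. For $i<d$, the interval $[0,x_i)$ lies between two disjoint unions of $O(\log M)$ such intervals whose total lengths differ by at most $1/M$. This proves item 1.

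Now let $x_1=1$. For $2\leq i\leq d-1$, write $\indic_{[0,x_i)}\circ\phi_i=\sum_{r\geq0}f_{i,r}$, where $f_{i,0}=x_i$ and the $f_{i,r}$ are the martingale differences for the partitions into classes modulo $p_i^r$. For $r\geq1$, the function $f_{i,r}$ is bounded by $1$, is supported in one class modulo $p_i^{r-1}$, and is a combination of characters of order exactly $p_i^r$. Thus $\#(Z\cap B)$ is the sum of the orthogonal random variables
$$
X_r:=\sum_{0\leq j<Mx_d}\ \prod_{i=2}^{d-1}f_{i,r_i}(\tau_i+j),\qquad r\in\Z_{\geq0}^{d-2}.
$$
We have $X_0=M|B|+O(1)$. If $r\neq0$, the summand is periodic in $j$, has sum zero over a period, and has at most $\prod_ip_i$ nonzero values in a period. Hence $|X_r|\leq C$. Moreover $X_r\neq0$ with probability at most $CM2^{-|r|}$. Item 2 follows because $\sum_r\min(1,M2^{-|r|})\leq C(\log M)^{d-2}$.
\end{proof}

\section{Blow-up in Boxes of All Shapes}\label{secBlow}

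For a large integer $m$ we set $s:=\lceil m/\log m\rceil$. We call a shape $r$ \textbf{admissible} if
$$
|r|\leq m+s\qquad\text{and}\qquad\min_ir_i\geq(d+2)s.
$$
If $F=\sum c_Rh_R$ is a potential, its \textbf{regular part} $G$ is the sum of the terms $c_Rh_R$ for which $R$ has admissible shape and $|c_R|\leq m$. The next result transfers the lower limit $\gamma$ to every large scale $2^m$.

\begin{prop}\label{blow}
For every large $m$ there is a pair $(Q,t)$, with $2^m\leq t<2^{m+1}$, whose potential $F$ and regular part $G$ satisfy, as $m\to+\infty$,
$$
\|F\|^2\leq(\gamma+o(1))\,m^{d-1},\qquad\|F-G\|^2=o(m^{d-1}).
$$
\end{prop}

\begin{proof}
\textbf{Step 1: Limiting distribution of the energy.} Write $n:=\lfloor\log_2N\rfloor$. Along a sequence $N\to+\infty$, choose families $Q_N$ such that $\#Q_N\leq2N$ and $n^{1-d}W(Q_N,N)\to\gamma$. Let $c_R$ be the coefficients of $(Q_N,N)$, and let $j(R)$ be the level of $R$ minus $n$. We define measures on $\Z\times\R$ by
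$$
\mu_N:=n^{1-d}\sum_R|R|\,c_R^2\ \delta_{(j(R),\,c_R)}.
$$
After extracting a subsequence, they converge vaguely to a measure $\mu$ of mass at most $\gamma$. In particular $\limsup_N\mu_N(A)\leq\mu(A)$ for every compact set $A$. Note that $\mu$ does not depend on $m$.

\medskip\noindent
\textbf{Step 2: Averaging over windows.} Fix $m$, and let $U$ be uniformly distributed among all dyadic boxes of level $n-m$. Each box is chosen with probability $|U|/b(n-m)$. Restricting to $U$ and rescaling, we obtain a random pair $(Q,t)$ with $t=N2^{m-n}\in[2^m,2^{m+1})$. Let $F$ be its potential and $G$ the regular part of $F$. A dyadic box $R\subset U$ is sent to a box of level $m+j(R)$, whose shape we call the relative shape of $R$. It contributes $|R|c_R^2/|U|$ to $\|F\|^2$.

Let $A\subset\Z\times\R$ be compact, and let $\mathcal S$ be a set of shapes with at most $\Lambda$ elements on each level. Let $Y$ be the total contribution of the boxes $R\subset U$ such that $(j(R),c_R)\in A$ and the relative shape of $R$ is in $\mathcal S$. A box $R$ and a relative shape determine at most one $U$. Consequently
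\begin{equation}\label{average}
\limsup_{N\to+\infty}\E Y\leq\limsup_{N\to+\infty}\frac{\Lambda\,n^{d-1}\mu_N(A)}{b(n-m)}\leq(d-1)!\,\Lambda\,\mu(A).
\end{equation}

\noindent
\textbf{Step 3: Crowded windows and very small boxes.} Since $\E\#Q\leq2t$, the event $\Omega:=\{\#Q\leq4^m\}$ has probability at least $1-2^{2-m}$. On $\Omega$, inequality \eqref{cR} shows that the sum of $|c_R|$ over the boxes $R\subset U$ of any given shape is at most $4^{m+1}$. Hence, for large $m$, the boxes with $j(R)>4m$ contribute at most
$$
\sum_{k>5m}b(k)\,2^{-k}\,16^{m+1}\leq1.
$$
On $\Omega$, all the other boxes $R\subset U$ have $(j(R),c_R)$ in the compact set $A_m:=[-m,4m]\times[-4^{m+1},4^{m+1}]$.

\medskip\noindent
\textbf{Step 4: Choice of a window.} Let $A_m':=[-m,s]\times[-m,m]$, and let $A_m''$ be the closure of $A_m\setminus A_m'$. As $\mu$ is finite and $A_m''\subset\{j>s\}\cup\{|c|\geq m\}$, we have $\mu(A_m'')\to0$. We use \eqref{average} three times.
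\begin{enumerate}
\item For $A_m'$ and the admissible shapes, we may take $\Lambda=b(m+s)$. Here $Y=\|G\|^2$, and the bound is at most $(\gamma+o(1))m^{d-1}$.
\item For $A_m'$ and the non-admissible shapes of level at most $m+s$, we may take $\Lambda=Csm^{d-2}$. The bound is $o(m^{d-1})$.
\item For $A_m''$ and all shapes of level at most $5m$, we may take $\Lambda=b(5m)$. The bound is again $o(m^{d-1})$.
\end{enumerate}
Thus there are positive numbers $\eta_m\to0$ such that, if $N$ is large enough in terms of $m$,
$$
\E\big[\|G\|^2\,\big|\,\Omega\big]\leq(\gamma+\eta_m)m^{d-1},\qquad
\E\big[\|F-G\|^2\,\big|\,\Omega\big]\leq\eta_mm^{d-1}.
$$
We choose a window in $\Omega$ for which $\|G\|^2+\eta_m^{-1/2}\|F-G\|^2$ does not exceed its conditional mean. Since $\|F\|^2=\|G\|^2+\|F-G\|^2$, it has both required properties.
\end{proof}

Although $G$ involves many shapes, it is carried by few grids. The faces of these grids have far fewer than $2^m$ cells.

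\begin{lemma}\label{group}
For large $m$ there is a set $\mathcal R$ of shapes, of cardinality $1\leq J\leq C(\log m)^d$, and a decomposition $G=\sum_{\rho\in\mathcal R}G_\rho$, such that $G_\rho$ is constant on the dyadic boxes of shape $\rho$ and
$$
|G_\rho|\leq m^{d+1},\qquad\rho_i\geq s,\qquad|\rho|-\rho_i\leq m-s\qquad(1\leq i\leq d).
$$
\end{lemma}

\begin{proof}
To an admissible shape $r$ we associate the shape $\rho$ given by $\rho_i:=s\lceil r_i/s\rceil$, and we group the terms of $G$ according to $\rho$. There are at most $(m/s+3)^d$ values of $\rho$. Each of them comes from at most $s^d$ shapes $r$, so $|G_\rho|\leq ms^d$. Finally $|\rho|-\rho_i\leq|r|-r_i+(d-1)s\leq m-s$.
\end{proof}

\section{Screening and Existence of the Limit}\label{secScreen}

\subsection{The screening result}

\begin{prop}\label{screen}
For every large $N$ there is a family $P$ of exactly $N$ points such that, as $N\to+\infty$,
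$$
L(P)^2\leq(\gamma+o(1))(\log_2N)^{d-1},\qquad\|D_P\|_\partial^2=o\big((\log N)^{d-1}\big).
$$
\end{prop}

\begin{proof}
Let $m:=\lceil\log_2(N\log N)\rceil$, so that $m\sim\log_2N$ and $2^m/(2m)\leq N\leq2^m$. We take $(Q,t)$, $F$ and $G$ from Proposition \ref{blow}, and $\mathcal R$, $J$ and $G_\rho$ from Lemma \ref{group}. We set
$$
\lambda:=(N/t)^{1/d},\qquad\ep:=m^{-2d-2}.
$$
Then $\lambda\to0$, and $\lambda\geq1/m$ for large $N$.

\medskip\noindent
\textbf{Step 1: A random subcube.} Let $a$ be uniform in $[0,1-\lambda)^d$. For a function $f$, write $\tilde f(x):=f(a+\lambda x)$. For every fixed $x\in[0,1]^d$ we have
\begin{equation}\label{trace}
\E|\tilde f(x)|^2\leq(1-\lambda)^{-d}\|f\|^2.
\end{equation}
Let $\tilde Q:=(Q-a)/\lambda$. On $[0,1)^d$, the measure $\tilde\nu:=\sum_{q\in\tilde Q}\delta_q-N\,dx$ and the function $\tilde F$ are related by \eqref{corners}.

The function $\tilde G_\rho$ is constant on the cells of a translated grid, with side lengths $\ell^\rho_i:=2^{-\rho_i}/\lambda$. Since $2^s$ grows faster than any power of $m$, Lemma \ref{group} gives, for large $N$,
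\begin{equation}\label{mesh}
\ell^\rho_i\leq\frac\ep2,\qquad\prod_{i\in u}\ell_i^\rho\geq2^{s-m}\quad\text{for every }u\subsetneq\{1,\dots,d\}.
\end{equation}

\noindent
\textbf{Step 2: The boundary terms.} Put $e_-:=\ep$ and $e_+:=1-\ep$, and
$$
I_-:=[0,e_-),\qquad I_0:=[e_-,e_+),\qquad I_+:=[e_+,1).
$$
The boxes $I_\omega:=\prod_iI_{\omega_i}$, for $\omega\in\{-,0,+\}^d$, partition the cube. We keep only the points of $\tilde Q$ which lie in the central box $I_{\mathbf 0}$. For a function $f$ on $[0,1]$, define
$$
T_0f:=f\,\indic_{I_0},\qquad T_-f:=-f(e_-)\,\indic_{[e_-,1]},\qquad T_+f:=f(e_+)\,\indic_{[e_+,1]}.
$$
The sum of these three functions vanishes on $I_-$, and equals $f(\min(x,e_+))-f(e_-)$ for $x\geq e_-$. Let $T_\omega:=\bigotimes_iT_{\omega_i}$. By \eqref{corners},
\begin{equation}\label{split}
\tilde\nu\big(I_{\mathbf 0}\cap[0,x)\big)=\tilde F(x)\indic_{I_{\mathbf 0}}(x)+\sum_{\omega\neq\mathbf 0}T_\omega\tilde F(x),\qquad x\in[0,1]^d.
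\end{equation}
By \eqref{trace} and Proposition \ref{blow},
\begin{equation}\label{easy}
\E\|\tilde F\indic_{I_{\mathbf 0}}\|^2\leq(\gamma+o(1))m^{d-1},\qquad
\E\|T_\omega(\tilde F-\tilde G)\|_*^2=o(m^{d-1}).
\end{equation}
It remains to fill each $I_\omega$, $\omega\neq\mathbf 0$, with points which balance the background there and cancel $T_\omega\tilde G$.

\medskip\noindent
\textbf{Step 3: Reservoirs.} Fix $\omega\neq\mathbf 0$ and let $u:=\{i:\omega_i=0\}$, which is a proper subset of $\{1,\dots,d\}$. Set
$$
M_\omega:=\left\lfloor\frac{N|I_\omega|}{2^{|u|}J}\right\rfloor,\qquad\text{so that}\qquad m^{-C}2^m\leq M_\omega\leq2^m.
$$
We regard $I_\omega$ as a torus. Let $Z_\omega\subset I_\omega$ be a rescaled copy of the random family of Lemma \ref{HR} with $M_\omega$ points, independent of $a$. We permute the coordinates so that the first direction of that lemma does not belong to $u$.

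Let $\Sigma_u$ be the set of vectors $\sigma\in\{0,1\}^d$ supported in $u$. The reservoir of $I_\omega$ is the union, with multiplicities, of the $2^{|u|}J$ cyclic translates
$$
Z_\omega+\sigma\ell^\rho,\qquad\rho\in\mathcal R,\quad\sigma\in\Sigma_u.
$$
Let $V_\omega(x)$ be the number of its points in $[0,x)$, minus $N|I_\omega\cap[0,x)|$. We apply Lemma \ref{HR} to each translate. The integer part in $M_\omega$ causes an error $O(J)$. This gives
\begin{equation}\label{res}
|V_\omega(x)|\leq CJm^{d-1}\ \text{ for all }x,\qquad
\E|V_\omega(x)|^2\leq CJ^2m^{d-2}\ \text{ for }x\in(I_0\cup\{1\})^d.
\end{equation}
For the second estimate, note that if $x_i\in I_0\cup\{1\}$ and $i\notin u$, then $[0,x_i)$ either contains $I_{\omega_i}$ or is disjoint from it. Note also that $V_\omega$ does not depend on $a$.

\medskip\noindent
\textbf{Step 4: Exchanges inside a reservoir.} Fix also $\rho\in\mathcal R$, and write $\ell=\ell^\rho$. Let $q\in Z_\omega$ be such that $q_i+\ell_i\in I_0$ for all $i\in u$, and consider the signed measure
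$$
\xi_q:=\sum_{\sigma\in\Sigma_u}(-1)^{|\sigma|}\delta_{q+\sigma\ell}.
$$
It has one atom in each of the translates attached to $\rho$. We may therefore add $\xi_q$ or $-\xi_q$ to the reservoir and still have a family of points. This can be done for any number of pairs $(\rho,q)$ at once, provided that each pair is used only once. The effect on the discrepancy function is
\begin{equation}\label{exchange}
\xi_q([0,x))=\prod_{i\in u}\indic_{\{q_i<x_i\leq q_i+\ell_i\}}\prod_{i\notin u}\indic_{\{q_i<x_i\}}.
\end{equation}
The term to be cancelled has nearly the same form:
\begin{equation}\label{target}
T_\omega\tilde G_\rho(x)=\psi(x_u)\prod_{i\in u}\indic_{I_0}(x_i)\prod_{i\notin u}\indic_{\{e_{\omega_i}\leq x_i\}},
\end{equation}
where $x_u=(x_i)_{i\in u}$, and $\psi$ is bounded by $m^{d+1}$ and constant on the cells $B=\prod_{i\in u}[y_i,y_i+\ell_i)$ of a grid. If $u$ is empty, there is just one cell. We call $B$ interior if $[y_i,y_i+2\ell_i]\subset I_0$ for all $i\in u$.

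For an interior cell $B$, let $n_B$ be an integer nearest to the value of $\psi$ on $B$. By item 1 of Lemma \ref{HR} and \eqref{mesh}, the number of points $q\in Z_\omega$ such that
\begin{equation}\label{nearcorner}
y_i\leq q_i<y_i+\ep\ell_i\qquad\text{for all }i\in u
\end{equation}
is at least
$$
M_\omega\,\ep^d\,2^{s-m}-Cm^{d-1}\geq m^{-C}2^s-Cm^{d-1}.
$$
For large $N$ this exceeds $m^{d+1}\geq|n_B|$. We select $|n_B|$ of these points, and for each of them we add $-\operatorname{sign}(n_B)\,\xi_q$ to the reservoir. Different cells use different points. Let $H_{\omega,\rho}(x)$ be the resulting change in the number of points in $[0,x)$, summed over all interior cells. At most $2^d$ cells contribute at a given $x$, so
\begin{equation}\label{Hsup}
|H_{\omega,\rho}(x)|\leq Cm^{d+1}\qquad\text{for all }x.
\end{equation}

\noindent
\textbf{Step 5: The error.} Let $X_i$ be the set of points of $[0,1)$ which lie in $[0,2\ep]$, in $[1-2\ep,1)$, or in an interval $[y,y+\ep\ell_i^\rho]$, where $\rho\in\mathcal R$ and $y$ is a node of the grid of $\tilde G_\rho$ in direction $i$. This set depends on $a$ but not on the $Z_\omega$, and its length is at most $CJ\ep$. We call $x\in[0,1]^d$ exceptional if $x_i\in X_i$ for some $i$.

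Suppose that $x$ is not exceptional, so that each $x_i$ lies in $(2\ep,1-2\ep)\cup\{1\}$. For $i\notin u$ we have $q_i\in I_{\omega_i}$, and the factors of index $i$ in \eqref{exchange} and \eqref{target} agree. If $x_i=1$ for some $i\in u$, both expressions vanish. Otherwise $x_u$ lies in an interior cell, by \eqref{mesh}. Moreover, for a point $q$ selected for a cell $B$, the first product in \eqref{exchange} equals $\indic_B(x_u)$, by \eqref{nearcorner} and the definition of $X_i$. In all cases
\begin{equation}\label{cancel}
\big|H_{\omega,\rho}(x)+T_\omega\tilde G_\rho(x)\big|\leq\tfrac12.
\end{equation}

Let $P'$ consist of $\tilde Q\cap I_{\mathbf 0}$ and of all the modified reservoirs, and let $D'$ be the discrepancy function of $(P',N)$. By \eqref{split},
$$
D'=\tilde F\indic_{I_{\mathbf 0}}+\sum_{\omega\neq\mathbf 0}T_\omega(\tilde F-\tilde G)+\Theta,\qquad
\Theta:=\sum_{\omega\neq\mathbf 0}\Big(V_\omega+\sum_{\rho\in\mathcal R}\big(H_{\omega,\rho}+T_\omega\tilde G_\rho\big)\Big).
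$$
By \eqref{res} and \eqref{Hsup}, we have $|\Theta|\leq CJm^{d+1}$ everywhere. The exceptional set has mass at most $CJ\ep$ for the measure $\bigotimes_i(dx_i+\delta_1)$. Outside this set, \eqref{res} and \eqref{cancel} give $\E\big[\Theta(x)^2\,\big|\,a\big]\leq CJ^2m^{d-2}$. Since $J\leq C(\log m)^d$, it follows that
$$
\E\|\Theta\|_*^2\leq CJ^2m^{d-2}+CJ^3\ep\,m^{2d+2}=o(m^{d-1}).
$$

\noindent
\textbf{Step 6: Conclusion.} We combine this with \eqref{easy} and choose a realization, as at the end of the proof of Proposition \ref{blow}, for which
$$
\|\tilde F\indic_{I_{\mathbf 0}}\|^2\leq(\gamma+o(1))m^{d-1},\qquad\|D'-\tilde F\indic_{I_{\mathbf 0}}\|_*^2=o(m^{d-1}).
$$
The function $\tilde F\indic_{I_{\mathbf 0}}$ vanishes whenever a coordinate equals $1$. Hence $\|D'\|^2\leq(\gamma+o(1))m^{d-1}$ and $\|D'\|_\partial^2=o(m^{d-1})$. In particular
$$
|\#P'-N|=|D'(1,\dots,1)|=o(m^{(d-1)/2}).
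$$
We add or remove this number of points arbitrarily. This changes $D'$ by $o(m^{(d-1)/2})$ uniformly, and produces the required family $P$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Set $\kappa_d^2:=\gamma/(\log2)^{d-1}$. By Lemma \ref{compare} and the definition of $\gamma$, each of the three ratios in the theorem has lower limit at least $\kappa_d$. By the same lemma, applied to the families of Proposition \ref{screen}, each has upper limit at most $\kappa_d$. We have seen that $\kappa_d$ is finite, and it is positive by Roth's lower bound \cite{Roth54}. \qed

\section{Consequence: Bounds for the Constant}\label{secBounds}

\subsection{Lower bound on the torus}

We use the positivity argument of Cassels and Montgomery (see \cite{Mont}) with Gaussian kernels, and integrate over their shapes.

Let $P$ be a family of $N$ points, and let $\ell_1,\dots,\ell_d>0$ have product $1/(2N)$. The periodization of $\exp(-\pi\sum_ix_i^2/\ell_i^2)$ is positive, is at least $1$ at the origin, and has Fourier coefficients $(2N)^{-1}\exp(-\pi\sum_i\ell_i^2k_i^2)$. Its sum over all differences $p_j-p_{j'}$ is at least $N$. Expanding this sum in Fourier series and removing the term $k=0$, we find
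\begin{equation}\label{CM}
\sum_{k\neq0}|S(k)|^2\prod_{i=1}^de^{-\pi\ell_i^2k_i^2}\geq N^2.
\end{equation}
We put $\ell_i=e^{-y_i}$ and integrate, with respect to $dy=dy_1\cdots dy_{d-1}$, over the simplex
$$
\mathcal T:=\Big\{y:\ \sum_iy_i=\log2N,\quad\min_iy_i\geq\sqrt{\log N}\Big\},\qquad|\mathcal T|\sim\frac{(\log N)^{d-1}}{(d-1)!}.
$$
For $k_i\neq0$ we have
$$
e^{-\pi\ell_i^2k_i^2}=\frac{\pi}{\ell_i^2}\cdot\frac{1}{2\pi^2k_i^2}\cdot g(\log|k_i|-y_i).
$$
If no coordinate of $k$ vanishes, we extend the integral to the whole hyperplane and obtain, with $\theta$ as in \eqref{perFourier},
$$
\int_{\mathcal T}\prod_ie^{-\pi\ell_i^2k_i^2}\,dy\leq4N^2\pi^d\,\theta(k)\,g^{*d}\Big(\log\frac{|k_1\cdots k_d|}{2N}\Big)\leq4N^2\pi^d\beta_d\,\theta(k).
$$
If $k_i=0$, the factor of index $i$ is $1\leq e^{-2\sqrt{\log N}}\ell_i^{-2}$. So if some coordinate of $k$ vanishes, the integral is at most $CN^2e^{-2\sqrt{\log N}}|\mathcal T|\,\theta(k)$, and the previous bound holds as well once $N$ is large. By \eqref{CM} and \eqref{perFourier},
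$$
|\mathcal T|\leq4\pi^d\beta_d\,L^{\per}(P)^2.
$$
Theorem \ref{main} now gives the left inequality in \eqref{twosided}.

\subsection{Upper bound from algebraic lattices}

Lattices coming from totally real fields were used for discrepancy by Frolov \cite{Frolov} and Skriganov \cite{Skr}. We estimate their mean energy.

Let $\Gamma^*$ be the image of the ring of integers of $\K$ under the $d$ real embeddings, multiplied by $\Delta_\K^{-1/(2d)}$. This lattice has covolume $1$, and so has its dual $\Gamma$. Let $z$ be uniform modulo $\Gamma$, and set
$$
Q:=N^{-1/d}(\Gamma+z)\cap[0,1)^d.
$$
For large $N$ we have $\#Q\leq2N$ for all $z$. By Parseval's identity on $\R^d/\Gamma$, the variance of the number of points of $Q$ in a box $B\subset[0,1)^d$ is $N^2\sum_\xi|\widehat{\indic_B}(\xi)|^2$, where $\xi$ runs over $N^{1/d}\Gamma^*\setminus\{0\}$. Moreover, for real $v\neq0$,
$$
\int_0^1(1-\ell)\frac{\sin^2(\pi\ell v)}{\pi^2v^2}\,d\ell=\frac{\chi(v)}{4\pi^2v^2},\qquad
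\chi(v):=1-\frac{\sin^2\pi v}{\pi^2v^2}\leq\min(1,4v^2).
$$
If $\xi$ comes from a generator of the principal ideal $\mathfrak a$, then $|\xi_1\cdots\xi_d|=N\,\mathrm N(\mathfrak a)\,\Delta_\K^{-1/2}$, where $\mathrm N(\mathfrak a)$ is the norm of $\mathfrak a$. Therefore \eqref{Wext} gives
\begin{equation}\label{latt}
w(N)\leq\E\,W(Q,N)=\frac{\Delta_\K}{(2\pi)^{2d}}\sum_{\mathfrak a}\frac1{\mathrm N(\mathfrak a)^2}\sum_\xi\prod_i\chi(\xi_i).
\end{equation}
Here $\mathfrak a$ runs over the nonzero principal ideals, and $\xi$ over the vectors coming from generators of $\mathfrak a$.

Fix $\mathfrak a$ and let $T:=\log(N\,\mathrm N(\mathfrak a)\Delta_\K^{-1/2})$, which is at least $1$ for large $N$. By Dirichlet's unit theorem, the vectors $y=(\log|\xi_i|)_i$ cover twice a translate of the unit lattice, inside the hyperplane $\sum_iy_i=T$. This lattice has covolume $\Reg_\K$ for the measure $dy_1\cdots dy_{d-1}$. Comparing volumes, we see that for $h\geq0$ the number of $\xi$ with $\min_iy_i\geq-h$ is at most
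$$
\frac{2\,(T+dh+C_\K)^{d-1}}{(d-1)!\,\Reg_\K}.
$$
We have $\prod_i\chi(\xi_i)\leq1$, and this product can exceed $v\in(0,1)$ only if $\min_iy_i\geq-\frac12\log\frac4v$. Hence
$$
\sum_\xi\prod_i\chi(\xi_i)\leq\frac{2}{(d-1)!\,\Reg_\K}\int_0^1\Big(T+\frac d2\log\frac4v+C_\K\Big)^{d-1}dv
=\frac{2\,T^{d-1}+O_\K(T^{d-2})}{(d-1)!\,\Reg_\K}.
$$
We insert this in \eqref{latt}. The series $\sum_{\mathfrak a}\mathrm N(\mathfrak a)^{-2}(\log\mathrm N(\mathfrak a))^{j}$ converges for every $j$, and for $j=0$ its sum is at most $\zeta_\K(2)$. Since $\kappa_d^2=\liminf w(N)/(\log N)^{d-1}$, the right inequality in \eqref{twosided} follows.

\subsection{Computation of the numerical values}

Since $g$ is a probability density, $\beta_d\leq\beta_2$ for all $d\geq2$. Let $K_0$ and $K_1$ be the modified Bessel functions. With $z=2\pi e^y$,
$$
g^{*2}(y)=z^2\int_\R e^{-z\cosh2v}\,dv=z^2K_0(z).
$$
The function $g$ is log-concave, hence so is $g^{*2}$. Thus $\log(z^2K_0(z))$ is a concave function of $\log z$, with slope $2-zK_1(z)/K_0(z)$. From \cite[Chapter 9]{AS} we have
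$$
\begin{array}{c|cccc}
z&K_0(z)&K_1(z)&z^2K_0(z)&2-zK_1(z)/K_0(z)\\ \hline
1.5&0.213806&0.277388&0.48106&0.0539\\
1.6&0.187955&0.240634&0.48116&-0.0484
\end{array}
$$
We use the tangent at $1.5$ for $z\leq1.55$, and the tangent at $1.6$ for $z\geq1.55$. This gives
$$
\beta_2\leq\max\Big\{0.48107\Big(\frac{1.55}{1.5}\Big)^{0.054},\ 0.48117\Big(\frac{1.6}{1.55}\Big)^{0.049}\Big\}<0.482.
$$
Consequently $\kappa_2>(16\pi^2\cdot0.482)^{-1/2}>0.1146$.

For $\K=\mathbb Q(\sqrt5)$ we have $\Delta_\K=5$, $\Reg_\K=\log\frac{1+\sqrt5}2$ and $\zeta_\K(2)=2\pi^4/(75\sqrt5)$. The right side of \eqref{twosided} is then equal to $\kappa_{\mathrm{Fib}}^2$. This completes the proof of Theorem \ref{bounds}. \qed

\begin{remark}
The cubic field $\K=\mathbb Q(\cos\frac{2\pi}7)$ has $\Delta_\K=49$, $\Reg_\K=0.5254\ldots$ and $\zeta_\K(2)=8\pi^6/7203$. Hence Theorem \ref{bounds} gives $0.0323<\kappa_3<0.0403$.
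\end{remark}

\end{document}
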